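\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Kb}{\mathbb{K}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\End}{\textup{End}}
\newcommand{\Ass}{\textup{Ass}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Nilpotent ideals of free Jordan algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Free Jordan algebras on at least $32$ generators have been known since 1985 to contain nilpotent elements. We show that three generators suffice, over any field of characteristic different from $2$. In characteristic $0$, we prove that the free Jordan algebra on any set of at least three generators, finite or infinite, contains a nonzero T-ideal with zero multiplication. A free Jordan algebra of characteristic $0$ is therefore semiprime if and only if its rank is at most two.
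\end{abstract}

\maketitle

\section*{Introduction}

In 1956, Shirshov proved that the free Jordan algebra on two generators embeds into a free associative algebra. With three generators this fails: there are identities of special Jordan algebras that do not hold in the Albert algebra \cite{AP,Gl}, and the free algebra has zero divisors \cite{Z1}. Zelmanov's structure theory \cite{Z1,Z2} shows that the polynomials vanishing both on special algebras and on the Albert algebra form a nil ideal. It does not say whether this ideal is zero.

Medvedev \cite{M1} found nonzero nilpotent elements when there are at least $32$ generators. The radical was studied further in \cite{M2,MZ}, and the special identities in three variables in \cite{Sv}. The bound $32$ is still the one quoted in the recent paper \cite{DH}. To our knowledge, two questions have remained open. Are there nilpotent elements in ranks $3$ to $31$? Is the free Jordan algebra of infinite rank semiprime? Nilpotent elements do not decide the second question, since a prime Jordan algebra may even contain absolute zero divisors \cite{Pch}.

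Our main result, Theorem \ref{main}, answers both questions in characteristic $0$. There is a nonzero Jordan polynomial in three variables whose values, in every Jordan algebra, generate an ideal with zero multiplication. The number of variables is the least possible. We also obtain nilpotent elements in rank three in every odd characteristic. By contrast, the free alternative algebra of rank three is semiprime \cite{Il}.

Our argument has a point of resemblance with the work of Leidwanger and Morier-Genoud \cite{LM} on the Lie antialgebras of Ovsienko \cite{Ov}. The even part of a Lie antialgebra acts on the odd part by one half of an associative representation, and products of odd elements obey a Leibniz rule. In \cite{LM}, these rules are used to control the even elements through the odd ones, and the whole algebra through an associative envelope. The same two rules hold for the Peirce spaces of an idempotent. We apply them to three idempotents at once and measure the failure of two half-actions to commute. A finiteness property of enveloping algebras then allows us to remove the idempotents and return to the free algebra.

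Two further ingredients come from alternative algebras. Intersecting a nuclear ideal with the associator ideal is a classical way to obtain an ideal of square zero, see \cite{ZSSS,Fi}. Our example is built from a non-split extension of the superalgebra $M_{1|1}$; extensions of this kind were studied by Pisarenko \cite{Pi}.

In Section \ref{Pre}, we fix the notation and state the classical results that we use.

In Section \ref{Two}, we introduce two polynomials $\kappa$ and $g$. Their values annihilate each other in the presence of three strongly connected idempotents.

In Section \ref{Links}, we remove the idempotents from this statement.

Section \ref{Ex} treats an algebra with three generators in which the two resulting ideals intersect. The main theorem and its consequences are proved there.

Section \ref{App} is an appendix with the proofs of the two finiteness statements used in Section \ref{Links}.

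\section{Jordan algebras, half-actions and coordinates}\label{Pre}

\subsection{Definitions}
The ground field $\Kb$ has characteristic $0$, except in Section \ref{charp}. Algebras are unital. The facts recalled in this section without proof can be found in \cite{Jac,McC,ZSSS}.

In a Jordan algebra $J$, let $R_x$ be the multiplication by $x$, and put
$$
U_x=2R_x^2-R_{x^2},\qquad D_{x,y}=[R_x,R_y],\qquad \{x,y,z\}=(xy)z+x(yz)-y(xz).
$$
The operators $D_{x,y}$ are derivations, and one has
\begin{gather}
R_{(xy)z}+R_xR_zR_y+R_yR_zR_x=R_xR_{yz}+R_yR_{zx}+R_zR_{xy},\label{RRR}\\
D_{xy,z}+D_{yz,x}+D_{zx,y}=0,\label{cyc}\\
b\{x,y,z\}=\{bx,y,z\}-\{x,by,z\}+\{x,y,bz\}.\label{str}
\end{gather}
The algebra $J$ is \textit{special} if it embeds into an associative algebra with the product $\frac12(xy+yx)$. By the Shirshov--Cohn theorem, a Jordan algebra generated by two elements is special. By Macdonald's theorem, an identity in three variables which is linear in one of them holds in all Jordan algebras as soon as it holds in the special ones.

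An algebra is \textit{semiprime} if it has no nonzero ideal $I$ with $I\cdot I=0$. We write $F(X)$ for the free Jordan algebra on a set $X$, and $F_3$ when $|X|=3$. A \textit{T-ideal} of $F(X)$ is an ideal stable under all endomorphisms. For a Jordan polynomial $p$, we denote by $p(J)$ the ideal generated by the values of $p$ in $J$.

\begin{lem}\label{ideals}
\textup{(a)} For an ideal $I$ of $J$, the set $I^\perp=\{z\in J\mid (zJ)I=0\}$ is the largest ideal whose product with $I$ is zero.

\textup{(b)} For a multihomogeneous polynomial $p$, there is a multilinear polynomial whose values span $p(J)$ in every $J$.
\end{lem}

\begin{proof}
(a) If $R_{zb}$ vanishes on $I$ for all $b$, then so does $R_{(zb)c}$, by \eqref{RRR}. Thus $I^\perp$ is an ideal, and its maximality is clear.

(b) The span $W_0$ of the values of $p$ is also spanned by the values of the full linearization $\tilde p$. It is therefore stable under derivations, and so are the spaces $W_{i+1}=JW_i$. It follows that $R_xR_zR_yw$, for $w\in W_0$, is symmetric in $x,y,z$ modulo $W_1$. By \eqref{RRR}, it belongs to $W_2$. So $W_2$ is an ideal, and we may take the polynomial $(\tilde p\,b)c$.
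\end{proof}

\subsection{Half-actions}
An idempotent $e$ gives the Peirce decomposition $J=J_1\oplus J_{1/2}\oplus J_0$ into eigenspaces of $R_e$, with $J_1J_0=0$. For $y,y'\in J_{1/2}$, let $\langle y,y'\rangle$ be the component of $yy'$ in $J_1$. For $z,z'\in J_1$, one has
\begin{eqnarray}
z(z'y)+z'(zy)&=&(zz')y,\label{half}\\
z\langle y,y'\rangle&=&\langle zy,y'\rangle+\langle y,zy'\rangle.\label{leib}
\end{eqnarray}
These classical relations are the axioms (LA1') and (LA2) of \cite{LM}, with $J_{1/2}$ in the role of the odd part. They have the following standard consequence.

\begin{lem}\label{absorb}
The set $Z=\{z\in J_1\mid zJ_{1/2}=0\}$ is an ideal of $J$, and $J_1/Z$ is special. The product of $Z$ with the ideal generated by $1-e$ is zero.
\end{lem}

\begin{proof}
By \eqref{half}, the map $z\mapsto 2R_z$ is a Jordan homomorphism $J_1\to\End(J_{1/2})$. Its kernel $Z$ is an ideal of $J_1$ annihilated by $J_{1/2}+J_0$, so it is an ideal of $J$. By \eqref{leib}, the space $J_0+J_{1/2}+\langle J_{1/2},J_{1/2}\rangle$ is an ideal annihilated by $Z$. It contains $1-e$.
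\end{proof}

A \textit{triple} is a family $(e_1,e_2,e_3)$ of orthogonal idempotents, whose sum need not be $1$. We put $e_0=1-e_1-e_2-e_3$ and denote the Peirce spaces by $J_{ij}=J_{ji}$. Elements of $\bigoplus_i J_{ii}$ are called \textit{diagonal}. For distinct $i,j,k$, relation \eqref{half} applied to $e_i+e_j$ gives
\begin{equation}\label{peirce}
n(xy)=(nx)y,\qquad (xm)y=x(my),\qquad x(x'y)+x'(xy)=(xx')y,
\end{equation}
where $n\in J_{ii}$, $m\in J_{jj}$, $x,x'\in J_{ij}$ and $y\in J_{jk}$. For any idempotent $e$, one also has
\begin{equation}\label{orth}
D_{e,z}=D_{z,z'}=0,\qquad z\in J_1(e),\quad z'\in J_0(e).
\end{equation}

\subsection{Hermitian matrices}\label{herm}
Orthogonal idempotents $e_i,e_j$ are \textit{strongly connected} if $u^2=e_i+e_j$ for some $u\in J_{ij}$. Each of them then lies in the ideal generated by the other. A triple is strongly connected if both pairs $e_1,e_2$ and $e_2,e_3$ are.

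Let $C$ be an alternative algebra, with associator $(x,y,z)=(xy)z-x(yz)$ and nucleus $N=\{n\mid (n,C,C)=0\}$. An involution of $C$ is \textit{nuclear} if all symmetric elements lie in $N$. In this case, the hermitian $3\times3$ matrices over $C$ form a Jordan algebra $H_3(C)$. Conversely, Jacobson's coordinatization theorem \cite[Chapter III]{Jac} states that \textit{a Jordan algebra with a strongly connected triple of sum $1$ is of this form, the $e_i$ being the diagonal matrix units}.

The associators generate the ideal $\Ass(C)=(C,C,C)C=C(C,C,C)$. We include the proof of the following well-known fact.

\begin{lem}\label{nuc}
The space $I=[N,N]C$ is an ideal of $C$ equal to $C[N,N]$, and $I\cdot\Ass(C)=\Ass(C)\cdot I=0$.
\end{lem}

\begin{proof}
For $n\in N$, one has $(nx,y,z)=n(x,y,z)$, $(xn,y,z)=(x,ny,z)$ and $(x,y,zn)=(x,y,z)n$. The associator is alternating, so all these elements are equal. In particular, $[N,C]\subset N$. Computing $(nx,n'y,z)$ in two ways shows that $[n,n']$ annihilates all associators on both sides. Next,
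$$
[[n,n'],x]=[[n,x],n']+[n,[n',x]]\in[N,N],
$$
so that $[N,N]C=C[N,N]$. The remaining assertions follow since $[N,N]\subset N$.
\end{proof}

\section{Two polynomials}\label{Two}

\subsection{The commutator of two half-actions}
Given a triple, the spaces $J_{12}$ and $J_{23}$ both act on $J_{13}$ by products of two multiplications. We put
$$
\kappa(x,x',y,y',z)=[R_xR_{x'},\,R_yR_{y'}]\,z.
$$

\begin{defn}
The subspace $\K(e_1,e_2,e_3)$ of $J_{13}$ is the span of the values of $\kappa$ for $x,x'\in J_{12}$, $y,y'\in J_{23}$ and $z\in J_{13}$.
\end{defn}

This space is zero if $J$ is special. Indeed, in an associative envelope the two operators act on each of $e_1ze_3$ and $e_3ze_1$ by multiplications on opposite sides.

\begin{prop}\label{propK}
Let $\K=\K(e_1,e_2,e_3)$.
\begin{enumerate}
\item[(a)] The space $\K$ lies in the ideal $Z$ attached to $e=e_1+e_2+e_3$ by Lemma \ref{absorb}. In particular, $\K=0$ if $e_1$ or $e_3$ belongs to the ideal generated by $e_0$.
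\item[(b)] For $n\in J_{11}+J_{33}$, one has $n\,\kappa(x,x',y,y',z)=\kappa(x,x',y,y',nz)$.
\item[(c)] If one of the $e_i$ is the sum of two orthogonal idempotents, then $\K$ is the sum of the spaces attached to the two triples obtained by replacing $e_i$ with one of its summands.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The algebra $J_1(e)/Z$ is special, so $\K\subset Z$. The second assertion holds because $e_1$ and $e_3$ act on $\K$ by $\frac12$.

(b) On $J_{13}$, put $\lambda(x,x')=R_xR_{x'}$ and $\rho=R_yR_{y'}$. Let $n\in J_{11}$. By \eqref{peirce}, the operator $R_n$ commutes with $\rho$, and
$$
\lambda(nx,x')=R_n\lambda(x,x'),\qquad \lambda(x,nx')=\lambda(x,x')R_n.
$$
Moreover, $\lambda(x,x)$ is the multiplication by an element of $J_{11}$, so $\kappa$ is skew-symmetric in $x,x'$. Consequently, multiplying any one of $x,x',z$ by $n$ multiplies the value of $\kappa$ by $n$. The case $n\in J_{33}$ is symmetric.

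(c) Let $e_1=f+f'$. By the previous paragraph, applying the projection $2R_f$ to a value of $\kappa$ amounts to applying it to $x$, $x'$ and $z$. So $f\K=\K(f,e_2,e_3)$, and similarly for $f'$. The same argument applies to $e_3$.

Let $e_2=f+f'$. We may assume that each of $x,x',y,y'$ lies in $J_{1/2}(f)$ or in $J_{1/2}(f')$. If $x$ and $x'$ are of different types, then $\lambda(x,x')=0$, and likewise for $y,y'$. If $x,x'$ are of one type and $y,y'$ of the other, then $\lambda$ and $\rho$ commute by \eqref{orth}. Only the two required cases remain.
\end{proof}

\subsection{An identity for commuting diagonals}
Let $a,x,y,z$ be variables and $\delta=R_{a^2}-R_a^2$. For a variable $v$, we denote by $r_v$ the substitution $v\mapsto av$, acting on polynomials linear in $v$. Define
\begin{equation}\label{defg}
g_0=\delta\big(\delta(D_{a,x}\,\delta y)\cdot\delta z\big),\qquad
g(a;x,y,z)=(r_z-r_x)^2(r_z-r_y)^2\,g_0.
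\end{equation}
The polynomial $g$ is homogeneous in $a$ and linear in $x,y,z$.

\begin{prop}\label{propg}
Suppose that $J$ has a triple of sum $1$ such that $D_{n,n'}=0$ for all diagonal $n,n'$. Then $g(J)=0$.
\end{prop}

\begin{proof}
(i) Let first $a=a_1+a_2+a_3$ be diagonal. The operators $R_{a_i}$ commute and preserve the Peirce spaces. For diagonal $n$, one has $\delta n=D_{n,a}a=0$.

Take each of $x,y,z$ in a Peirce space. Then $g$ vanishes if one of $x$, $y$, $z$ is diagonal, or if one of the two outer operators $\delta$ is applied to a diagonal element. We are left with
$$
x\in J_{ij},\qquad y\in J_{jk},\qquad z\in J_{ij}\ \text{ or }\ z\in J_{jk},
$$
where $i,j,k$ are distinct. By \eqref{peirce}, $D_{a,x}y=((a_i-a_j)x)y$. On $J_{ik}$, the operator $\delta$ is a polynomial in $R_{a_i},R_{a_k}$, and these can be moved onto $x$ and $y$. Hence $g_0$ is a sum of terms $\delta((Px\cdot Qy)\cdot\delta z)$, where $P,Q$ are polynomials in the $R_{a_l}$. By the symmetry between $x$ and $y$ in such terms, it suffices to show that $(r_z-r_x)^2$ annihilates $z(xy)$ for $z\in J_{ij}$.

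Relations \eqref{peirce} give
$$
(az)(xy)-z((ax)y)=[R_{a_j},R_zR_x]\,y.
$$
On $J_{jk}$ one has $2R_zR_x=R_{zx}+D_{z,x}$, and $zx$ is diagonal. So $2[R_{a_j},R_zR_x]$ is the multiplication by the diagonal element $-D_{z,x}a_j$. It commutes with $R_{a_j}$, as required.

(ii) Let $b\in J$ be arbitrary, and $a_0=e_1+2e_2+3e_3$. The algebra $J[\tau]/(\tau^m)$ also satisfies the hypothesis. For $c\in J_{ij}$ with $i\neq j$, one has $D_{e_i,c}\,a_0=\frac14(j-i)c$. Applying automorphisms $\exp(\tau^lD_{e_i,c})$ for $l=1,2,\dots$, we can therefore make $a_0+\tau b$ diagonal. By (i), $g(a_0+\tau b;x,y,z)=0$. For $m$ larger than the degree of $g$ in $a$, the top coefficient in $\tau$ is $g(b;x,y,z)$.
\end{proof}

\subsection{Strongly connected triples}

\begin{prop}\label{base}
If a triple in $J$ is strongly connected, then $\K(e_1,e_2,e_3)\subset g(J)^\perp$.
\end{prop}

\begin{proof}
Put $e=e_1+e_2+e_3$ and write $J_1(e)=H_3(C)$. The algebra $H_3(C/\Ass(C))$ is special, so $\K(e_1,e_2,e_3)$ lies in $P=Z\cap H_3(\Ass(C))$. This is an ideal of $J$, since $J_{1/2}+J_0$ annihilates $Z$.

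Let $I$ be as in Lemma \ref{nuc}, and let $Q$ be the sum of $H_3(I)$ and the ideal generated by $1-e$. It is an ideal of $J$, and $PQ=0$ by Lemmas \ref{absorb} and \ref{nuc}. Now $J/Q$ is a quotient of $H_3(C/I)$, and the symmetric elements of $C/I$ are nuclear and commute with each other. Proposition \ref{propg} gives $g(J)\subset Q$.
\end{proof}

\section{Links between triples and free algebras}\label{Links}

A free Jordan algebra has no idempotents other than $0$ and $1$. In this section, we turn Proposition \ref{base} into an identity of all Jordan algebras.

\subsection{Polynomials with coefficients}
Let $B$ be a Jordan algebra. A \textit{$B$-algebra} is a Jordan algebra together with a unital homomorphism from $B$. Elements of the free $B$-algebra on $v_1,\dots,v_n$ are called \textit{$B$-polynomials}. The \textit{enveloping algebra} $\U(B)$ is the associative algebra generated by the symbols $R_b$, $b\in B$, subject to the relations which hold on every $B$-algebra.

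A \textit{substitution operator} on multilinear $B$-polynomials is a linear combination of maps
$$
w(v_1,\dots,v_n)\mapsto w(\omega_1v_1,\dots,\omega_nv_n),\qquad \omega_i\in\U(B).
$$

\begin{defn}
The algebra $B$ is \textit{admissible} if it contains an element $a$ such that $R_a$ is central in $\U(B)$ and $B$ is a finitely generated $\Kb[R_a]$-module.
\end{defn}

\begin{prop}\label{local}
Let $B$ be admissible, $w$ a multilinear $B$-polynomial and $\e$ a substitution operator. Suppose that for every ideal $\ga\subset B$ of finite codimension, there is $j$ such that $\e^jw$ vanishes on all $B/\ga$-algebras. Then there is $j$ such that $\e^jw$ vanishes on all $B$-algebras.
\end{prop}

\begin{prop}\label{adm}
The following algebras, given by generators and relations, are admissible:
\begin{enumerate}
\item[\textbullet] $B_1=\Kb[a]$;
\item[\textbullet] $B_2$, generated by a triple and an element $u$ of the Peirce space of index $12$;
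\item[\textbullet] $B_3$, generated by a triple and elements $u,v$ of the Peirce spaces of indices $12$ and $23$, with $u^2=e_1+e_2$.
\end{enumerate}
\end{prop}

\noindent
Both propositions are proved in Section \ref{App}.

\subsection{Removing the idempotents}

\begin{thm}\label{orthog}
There is a Jordan polynomial $s$ with rational coefficients such that, for every Jordan algebra $J$,
\begin{enumerate}
\item[(a)] $s(J)\cdot g(J)=0$;
\item[(b)] $\K(e_1,e_2,e_3)\subset s(J)$ for every strongly connected triple in $J$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{ideals}, the ideal $g(J)$ is spanned by the values of a multilinear polynomial $\gamma$, and the condition $k\in g(J)^\perp$ means that $(kb)\gamma=0$ identically in $b$ and in the variables of $\gamma$. The identity that we construct has rational coefficients, so we may assume that $\Kb$ is algebraically closed.

We need a remark on algebraic elements. Let $c\in J_{ij}$, $i\ne j$, satisfy $\dim\Kb[c]\le d$. There is an idempotent $f\in c^2\Kb[c^2]$ such that $fc^2$ is invertible in $f\Kb[c^2]$ and $c^{2d}=fc^{2d}$. Write $f=f_i+f_j$ with $f_i\in J_{ii}$, $f_j\in J_{jj}$. If $q\in f\Kb[c^2]$ is a square root of the inverse of $fc^2$, then $qc\in J_{ij}\cap J_1(f)$ and $(qc)^2=f$. Thus $f_i$ and $f_j$ are strongly connected. We call them the \textit{supports} of $c$.

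\begin{lem}\label{step1}
There is $m$ such that $R_{v^2}^m\,\K(e_1,e_2,e_3)\subset g(J)^\perp$ whenever $e_1,e_2$ are strongly connected and $v\in J_{23}$.
\end{lem}

\begin{proof}
We use Proposition \ref{local} for $B_3$. Take $w=(\kappa\, b)\gamma$, where the arguments of $\kappa$ are the appropriate Peirce components of five variables, and let $\e$ be the substitution $z\mapsto v^2z$. By Proposition \ref{propK}(b), it suffices to prove the inclusion with $m=d$ when the image of $B_3$ in $J$ has dimension at most $d$.

Let $f_2,f_3$ be the supports of $v$. Then $f_1=U_uf_2$ is an idempotent of $J_{11}$, strongly connected to $f_2$ by $2f_2u$. On $J_{13}$, the operator $R_{v^2}^d$ is proportional to the multiplication by $e_3v^{2d}\in J_1(f_3)$. Therefore
$$
R_{v^2}^d\,\K(e_1,e_2,e_3)\subset f_3\,\K(e_1,e_2,e_3)=\K(e_1,e_2,f_3).
$$
Split $e_1$ and $e_2$ along $f_1$ and $f_2$, using Proposition \ref{propK}(c). Each of $f_1,f_2$ generates an ideal containing $f_3$. By Proposition \ref{propK}(a), only the summand $\K(f_1,f_2,f_3)$ can be nonzero. Proposition \ref{base} applies to it.
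\end{proof}

\begin{lem}\label{step2}
There is $l$ such that $R_{v^2}^mR_{u^2}^l\,\K(e_1,e_2,e_3)\subset g(J)^\perp$ for every triple and all $u\in J_{12}$, $v\in J_{23}$.
\end{lem}

\begin{proof}
We use Proposition \ref{local} for $B_2$. Now $w$ is the full linearization in $v$ of $((R_{v^2}^m\kappa)b)\gamma$, again with Peirce projections inserted, and $\e$ is the substitution $z\mapsto u^2z$. It suffices to prove the inclusion with $l=d$ when $\dim\Kb[u]\le d$.

Let $f_1,f_2$ be the supports of $u$. As in the previous lemma,
$$
R_{u^2}^d\,\K(e_1,e_2,e_3)\subset\K(f_1,e_2,e_3)=\K(f_1,f_2,e_3).
$$
Put $v'=2f_2v$. The element $v^2-v'^2$ lies in the ideal generated by $e_2-f_2$, which annihilates $\K(f_1,f_2,e_3)$ by Lemma \ref{absorb}. We may thus replace $v$ by $v'$ and apply Lemma \ref{step1} to the triple $(f_1,f_2,e_3)$.
\end{proof}

Let $k$ be the full linearization of $R_{v^2}^mR_{u^2}^l\,\kappa(x,x',y,y',z)$. It is an ordinary Jordan polynomial. Each of its variables $v_\nu$ has a type $12$, $23$ or $13$. By Lemma \ref{step2}, the value of $k$ lies in $g(J)^\perp$ if the variables lie in the Peirce spaces of their types for some triple.

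To a variable $v_\nu$ of type $ij$, attach two indeterminates $t_\nu,t'_\nu$, of colours $i$ and $j$. Let $\e_0$ be the product of the squared differences of all pairs of indeterminates of different colours. Let $\e$ be the sum of the images of $\e_0$ under the group generated by the transpositions $t_\nu\leftrightarrow t'_\nu$. We regard $\e$ as a substitution operator over $B_1=\Kb[a]$, by letting $t_\nu+t'_\nu$ and $t_\nu t'_\nu$ act on $v_\nu$ as $2R_a$ and $U_a$.

Let us check the hypothesis of Proposition \ref{local} for $w=(kb)\gamma$. Suppose that $a$ is a root of a fixed nonzero polynomial, and let $f_\theta$ be its spectral idempotents. We may take each $v_\nu$ in the Peirce space of a pair $f_{\theta_\nu},f_{\theta'_\nu}$. On this space, $2R_a-\theta_\nu-\theta'_\nu$ and $U_a-\theta_\nu\theta'_\nu$ are nilpotent of bounded order. If the polynomial $\e$ vanishes at $(\theta_\nu,\theta'_\nu)_\nu$, then a bounded power of the operator $\e$ annihilates these arguments. Otherwise, the pairs can be ordered so that values of different colours are different. Let $e_i$ be the sum of the $f_\theta$ over the values $\theta$ of colour $i$. This is a triple for which every $v_\nu$ has its prescribed type, so $\e^jw$ vanishes on these arguments for all $j$.

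We conclude that, for some $j$, all values of the Jordan polynomial $s=\e^jk$, in the variables $a$ and $v_\nu$, belong to the ideal $g(J)^\perp$. This gives (a).

For (b), take $a=e_1+2e_2+3e_3$ and choose $u\in J_{12}$, $v\in J_{23}$ with $u^2=e_1+e_2$ and $v^2=e_2+e_3$. On arguments of the prescribed types, $\e$ acts by a positive integer. Both $R_{u^2}$ and $R_{v^2}$ act on $J_{13}$ by $\frac12$. So $s$ specializes to a nonzero multiple of $\kappa$.
\end{proof}

\section{An algebra with three generators}\label{Ex}

\subsection{The coordinate algebra}
Let $\Lambda$ be the Grassmann algebra on $\xi_0,\dots,\xi_4$. Let $A$ be the algebra of $2\times2$ matrices over $\Lambda$ with even diagonal entries and odd off-diagonal entries. The matrices with the opposite parities form an associative $A$-bimodule $M$. On $C=A\oplus M\eta$, where $\eta$ is a formal symbol, define
$$
(\alpha+\mu\eta)(\beta+\nu\eta)=\alpha\beta+\big(\alpha\nu+\mu\beta+\omega(\alpha,\beta)\big)\eta,
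\qquad
\omega(\alpha,\beta)=\begin{pmatrix}0&\alpha_{21}\beta_{21}\\0&0\end{pmatrix}.
$$
Define a linear map $*$ on $A$ and on $M$, respectively, by
$$
\begin{pmatrix}p&q\\r&t\end{pmatrix}^*=\begin{pmatrix}t&q\\-r&p\end{pmatrix},
\qquad
\begin{pmatrix}P&Q\\R&T\end{pmatrix}^*=\begin{pmatrix}T&-Q\\R&P\end{pmatrix}.
$$

\begin{prop}
The algebra $C$ is alternative, and $*$ is a nuclear involution.
\end{prop}

\begin{proof}
An associator with an argument in $M\eta$ is zero. Let $\alpha_i\in A$ have entries $p_i,q_i,r_i,t_i$, and put $d_i=t_i-p_i$. The coefficient of $\eta$ in $(\alpha_1,\alpha_2,\alpha_3)$ is
$$
\omega(\alpha_1,\alpha_2)\alpha_3-\alpha_1\omega(\alpha_2,\alpha_3)
+\omega(\alpha_1\alpha_2,\alpha_3)-\omega(\alpha_1,\alpha_2\alpha_3).
$$
Expanding, we get
\begin{equation}\label{assoc}
(\alpha_1,\alpha_2,\alpha_3)=
\begin{pmatrix}r_1r_2r_3&\ d_1r_2r_3+d_2r_3r_1+d_3r_1r_2\\0&-r_1r_2r_3\end{pmatrix}\eta.
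\end{equation}
This is alternating, since the $r_i$ are odd and the $d_i$ are even.

Multiplying the matrices, one finds $(\alpha\beta)^*=\beta^*\alpha^*$ and
$$
(\alpha\mu)^*=\begin{pmatrix}rQ+tT&-pQ-qT\\rP+tR&pP+qR\end{pmatrix}=\mu^*\alpha^*.
$$
Applying $*$ gives $(\mu\alpha)^*=\alpha^*\mu^*$. Also, $\omega(\alpha,\beta)^*=-\omega(\alpha,\beta)=\omega(\beta^*,\alpha^*)$. So $*$ is an involution. A symmetric element of $A$ has $r=0$ and $t=p$, and is nuclear by \eqref{assoc}.
\end{proof}

Consider the elements
$$
n=\begin{pmatrix}0&\xi_0\\0&0\end{pmatrix},\qquad
x_i=\begin{pmatrix}0&0\\\xi_i&0\end{pmatrix},\quad 1\le i\le4,\qquad
\varphi=x_4\,(x_1,x_2,x_3).
$$
With $\xi=\xi_4\xi_1\xi_2\xi_3$, formula \eqref{assoc} gives
\begin{equation}\label{nphi}
\varphi=\begin{pmatrix}0&0\\\xi&0\end{pmatrix}\eta,\qquad
[n,\varphi]=\begin{pmatrix}\xi_0\xi&0\\0&-\xi_0\xi\end{pmatrix}\eta\neq0.
\end{equation}
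Note that $n$ and $\varphi$ are symmetric.

\subsection{The Jordan algebra}
Let $E_{ij}$ be the $3\times3$ matrix units and $e_i=E_{ii}$. For $c\in C$ and $i\ne j$, write $c[ij]=cE_{ij}+c^*E_{ji}$. In $H_3(C)$, one has $2\,c[ij]\cdot c'[jk]=(cc')[ik]$ for distinct $i,j,k$. Let $L$ be the subalgebra generated by the three elements
\begin{gather*}
a_0=e_1+2e_2+3e_3,\qquad 1[12]+1[23]+x_4[13],\\
nE_{11}+x_1[12]+x_2[13]+x_3[23].
\end{gather*}
It contains the $e_i$, and hence all the Peirce components of its generators. In particular, $(e_1,e_2,e_3)$ is a strongly connected triple in $L$.

\begin{prop}\label{meet}
\textup{(a)} The element $\varphi E_{11}$ lies in the ideal of $L$ generated by the subspace $\K(e_1,e_2,e_3)$ of $L$.

\textup{(b)} One has $g(a_0+nE_{11};\,\varphi E_{11},\,1[12],\,1[23])\neq0$.
\end{prop}

\begin{proof}
(a) One computes
$$
16\,\kappa\big(x_1[12],1[12],x_3[23],1[23],x_2[13]\big)=-(x_1,x_2,x_3)[13].
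$$
Multiplying by $1[12]$, and then by $x_4[12]=2\,x_4[13]\cdot1[23]$, we obtain a nonzero multiple of $\varphi[13]$. Finally, $e_1(\varphi[13]\cdot1[13])=\varphi E_{11}$.

(b) In every term of \eqref{defg}, the second argument $x$ of $D_{a,x}$ stays in $L_{11}$. Since $D_{a_0,x}=0$, this operator equals $D_{nE_{11},x}$ and contributes a factor $\xi_0$. As $\xi_0^2=0$, all other occurrences of $a$ may be replaced by $a_0$. Then $r_x,r_y,r_z$ act by $1,\frac32,\frac52$, and $\delta$ acts on $L_{ij}$ by $\frac14(i-j)^2$. Moreover,
$$
D_{nE_{11},\,\varphi E_{11}}\,1[12]=\textstyle\frac14\,[n,\varphi][12].
$$
So the value of $g$ is a nonzero multiple of $[n,\varphi][13]$, and we conclude by \eqref{nphi}.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Over a field of characteristic $0$, there is a nonzero Jordan polynomial $h$ in three variables such that $h(J)\cdot h(J)=0$ for every Jordan algebra $J$. For any set $X$, the following conditions are equivalent:
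\begin{enumerate}
\item[(i)] $F(X)$ has a nonzero T-ideal with zero multiplication;
\item[(ii)] $F(X)$ is not semiprime;
\item[(iii)] $F(X)$ has a nonzero nilpotent element;
\item[(iv)] $|X|\ge3$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a surjection $F_3\to L$. It maps $s(F_3)$ onto $s(L)$. By Theorem \ref{orthog}(b) and Proposition \ref{meet}(a), the element $\varphi E_{11}$ has a preimage $x\in s(F_3)$. Let $a,y,z$ be preimages of $a_0+nE_{11}$, $1[12]$, $1[23]$, and put $h=g(a;x,y,z)$.

By Proposition \ref{meet}(b), $h\ne0$. Since $g$ is linear in $x$, we have $h\in s(F_3)\cap g(F_3)$. Hence $h(J)\subset s(J)\cap g(J)$ for every $J$, and this ideal has zero multiplication by Theorem \ref{orthog}(a).

For $|X|\ge3$, the algebra $F_3$ embeds into $F(X)$, so (iv) implies (i). The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear. For $|X|\le2$, the algebra $F(X)$ embeds into a free associative algebra, which has no nonzero nilpotent elements.
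\end{proof}

\begin{rem}
A nilpotent polynomial has no constant term, so the theorem also holds for free Jordan algebras without unit. The exponents in the construction of $s$ come from Proposition \ref{local}, and the proof gives no bound for the degree of $h$.
\end{rem}

\begin{cor}
The identity $h=0$ holds in every semiprime Jordan algebra and in the Grassmann envelope of every semiprime Jordan superalgebra. These algebras therefore generate a proper subvariety of the variety of Jordan algebras.
\end{cor}

\begin{proof}
For algebras this is immediate. In a superalgebra, the values of the super versions of the multilinear consequences of $h$ span a graded ideal. Its multiplication is zero, by Theorem \ref{main} applied to the Grassmann envelope, so this ideal vanishes.
\end{proof}

\subsection{Positive characteristic}\label{charp}
Nilpotent elements can be obtained without Section \ref{Links}, at the price of two deeper results. Let $S$ and $T$ be the ideals of $F_3$ consisting of the identities of all special algebras, and of the split Albert algebra over the algebraic closure of $\Kb$, respectively. By Zelmanov's structure theory \cite{Z1,Z2} (see \cite{McC}), \textit{the ideal $S\cap T$ is nil}. By the Albert--Paige theorem \cite{AP} (see \cite{McC}), \textit{if $H_3(C')$ is a homomorphic image of a special algebra, then $C'$ is associative}.

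\begin{prop}
Over any field of characteristic different from $2$, the algebra $F_3$ has a nonzero nil ideal.
\end{prop}

\begin{proof}
We show that $S\cap T\ne0$. Both ideals are defined over the prime field, so we may assume that $\Kb$ is algebraically closed.

The construction of $L$, Proposition \ref{meet} and part (i) of the proof of Proposition \ref{propg} remain valid. One only has to take $a_0=\sum\theta_ie_i$ with distinct $\theta_i$ such that $2\theta_1\ne\theta_2+\theta_3$. In the Albert algebra, the elements with three distinct eigenvalues are Zariski dense, and each of them is diagonal for a triple of sum $1$ with $J_{ii}=\Kb e_i$. Hence $g(F_3)\subset T$.

The quotient of $L$ by the image of $S$ is special, by the coordinatization theorem and the Albert--Paige theorem. So this image contains $\K(e_1,e_2,e_3)$, and $\varphi E_{11}$ has a preimage $x\in S$. The element $g(a;x,y,z)$, formed as in the proof of Theorem \ref{main}, is nonzero and lies in $S\cap T$.
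\end{proof}

\section{Appendix: the finiteness arguments}\label{App}

\subsection{Proof of Proposition \ref{local}}
Let $\Sigma\subset\U(B)$ be the subalgebra generated by $R_a$ and $R_{a^2}$. It is central, since $D_{a^2,b}=2D_{a,ab}$ by \eqref{cyc}. Identity \eqref{RRR} then gives
\begin{equation}\label{rec}
R_{a(ab)}=2R_aR_{ab}-U_aR_b,\qquad b\in B.
\end{equation}

\begin{lem}\label{fin1}
The algebra $\U(B)$ is a finitely generated $\Sigma$-module.
\end{lem}

\begin{proof}
By \eqref{rec} and admissibility, the $\Sigma$-module $V$ spanned by the $R_b$ has finitely many generators $R_{b_1},\dots,R_{b_p}$. Filter $\U(B)$ by the powers of $V$. By \eqref{RRR}, a product of operators $R_{b_i}$ is, modulo lower terms, skew-symmetric in the factors in odd positions. Hence $\U(B)=V^{2p}$.
\end{proof}

For a nonempty set $Y$ of variables, let $N_Y$ be the space of multilinear $B$-polynomials in exactly these variables. The commutative noetherian algebra $\Rc_Y=\Sigma^{\otimes Y}$ acts on $N_Y$ by substitutions. The algebra $\U(B)$ acts on $N_Y$ by multiplications from outside. The two actions commute.

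\begin{lem}\label{fin2}
The $\Rc_Y$-module $N_Y$ is finitely generated.
\end{lem}

\begin{proof}
For $|Y|=1$ this is Lemma \ref{fin1}. Otherwise, $N_Y$ is the sum of the spaces $\U(B)(N_{Y'}N_{Y''})$ over the partitions of $Y$ into two nonempty parts. Let $W$ be the span of the elements $\{u,a^i,u'\}$, where $u\in N_{Y'}$, $u'\in N_{Y''}$ and $i\ge0$. It contains $N_{Y'}N_{Y''}$, and it is stable under the outer action of $\Sigma$ by \eqref{str}. Macdonald's theorem gives
$$
\{u,a^{i+2},u'\}=2\{au,a^{i+1},u'\}-\{U_au,a^i,u'\},
$$
so the exponents $i=0,1$ suffice. By induction, $W$ is a finitely generated $\Rc_Y$-module. By Lemma \ref{fin1}, $\U(B)W$ is a finite sum of images of $W$ under $\Rc_Y$-linear maps.
\end{proof}

Let $N$ and $\Rc$ correspond to the set of all variables of $w$. Since $\Sigma$ is central, $\e$ commutes with $\Rc$, and $N$ is a finitely generated module over the polynomial ring $\Rc[\e]$.

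Suppose that $\e^jw\ne0$ for all $j$. By the Nullstellensatz, some maximal ideal $\gn$ of $\Rc[\e]$ contains the annihilator of $w$ and does not contain $\e$. By Krull's intersection theorem, $w\notin\gn^lN$ for some $l$. As $\e$ is invertible on $N/\gn^lN$, we get
\begin{equation}\label{krull}
\e^jw\notin\gn^lN\quad\text{for all } j.
\end{equation}

Let $\gn_Y$ be the preimage of $\gn$ in $\Rc_Y$. By Lemma \ref{fin2}, the $\U(B)$-module $E=\bigoplus_YN_Y/\gn_Y^lN_Y$ is finite-dimensional. By \eqref{rec}, the map
$$
B\to\End(E)^2,\qquad b\mapsto(R_b,R_{ab}),
$$
intertwines $R_a$ with the operator $(P,Q)\mapsto(Q,\,2R_aQ-U_aP)$. Let $f$ be the characteristic polynomial of this operator. Then $\ga=f(R_a)B$ is an ideal of finite codimension, and $R_b$ vanishes on $E$ for all $b\in\ga$.

A multilinear $B$-polynomial vanishing on all $B/\ga$-algebras lies in the ideal generated by $\ga$. It is thus a sum of monomials, each containing a product $bu$ with $b\in\ga$ and $u\in N_Y$ for some nonempty $Y$. Since $bu\in\gn_Y^lN_Y$, such a polynomial belongs to $\gn^lN$. The hypothesis of the proposition now contradicts \eqref{krull}. \qed

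\subsection{Proof of Proposition \ref{adm}}
The case of $B_1$ is clear, since the operators $R_{a^i}$ commute.

Let $B$ be $B_2$ or $B_3$. It is generated by $e_1+2e_2+3e_3$ together with $u$, respectively $u+v$. So it is special. Let $\mathcal A$ be an associative algebra containing $B$ and generated by it. Put
$$
a=u^2\ \text{ for } B_2,\qquad a=v^2+U_u(v^2)\ \text{ for } B_3.
$$
The algebra $\mathcal A$ is generated by the $e_i$ and the blocks $u_{ij}=e_iue_j$, together with $v_{ij}=e_ive_j$ in the case of $B_3$. In that case, $u_{12}u_{21}=e_1$, $u_{21}u_{12}=e_2$ and
$$
a=u_{12}v_{23}v_{32}u_{21}+v_{23}v_{32}+v_{32}v_{23}.
$$
In both cases, $a$ commutes with the generators of $\mathcal A$, and the product of a block with the opposite block is some $e_i$ or $ae_i$. It follows that each $e_i\mathcal Ae_j$ is a cyclic $\Kb[a]$-module, and that $e_i\mathcal Ae_i=\Kb[a]e_i$. In particular, the submodule $B$ of $\mathcal A$ is finitely generated over $\Kb[a]$.

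It remains to show that $D_{a,b}=0$ on every $B$-algebra. Put $a_i=ae_i$. An element $b\in B_{ii}$ is a linear combination of $e_i$ and powers of $a_i$, so $D_{a,b}=0$ by \eqref{orth}. Let $b\in B_{ij}$ with $i\ne j$. Identity \eqref{cyc}, applied to $e_i,a_i,b$, gives $D_{a_i,b}=2D_{e_i,a_ib}$, and similarly for $j$. Since $a$ is central in $\mathcal A$, the Jordan products $a_ib$ and $a_jb$ are equal. Using \eqref{orth} once more, we obtain
$$
D_{a,b}=D_{a_i,b}+D_{a_j,b}=2D_{e_i+e_j,\,a_ib}=0.
$$
This completes the proof. \qed

\end{document}
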